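\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\e{\mathbf{e}}
\def\T{\mathsf{T}}
\def\X{\mathsf{X}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\fM{\mathfrak{M}}
\def\va{\mathbf{a}}
\def\vp{\mathbf{p}}
\def\vq{\mathbf{q}}
\def\vu{\mathbf{u}}
\def\vx{\mathbf{x}}
\def\vy{\mathbf{y}}

\begin{document}

\title[Weyl's metric theorem for distinct integers]{Rearranged exponential sums and the exponent $3/2$ in Weyl's metric theorem}
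\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_1,a_2,\ldots$ be distinct integers, listed in any order. Erd\H{o}s and Koksma, and Cassels, proved that for almost all $x$ the discrepancy of $a_1x,\ldots,a_Nx$ modulo one is
$$
O\bigl(N^{1/2}(\log N)^{5/2+\eps}\bigr).
$$
We show that the optimal exponent of the logarithm is $3/2$, and that it is the same in every dimension. The lower bound holds already for exponential sums. Its proof also shows that the Menshov--Rademacher multiplier $(\log n)^2$ is sharp for the rearranged trigonometric system, up to a factor $(\log\log n)^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $\T_d=(\R/\Z)^d$, $\T=\T_1$ and $\e(t)=\exp(2\pi it)$. Given a sequence $(a_n)_{n\ge1}$ of distinct integers, we study the sums
$$
S(x;N)=\sum_{n=1}^N\e(a_nx),\qquad x\in\T,
$$
and the {\it discrepancy\/}
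$$
D_d(\vx;N)=\sup_{\cI}\bigl|\#\{n\le N:~a_n\vx\in\cI\}-N\lambda(\cI)\bigr|,\qquad \vx\in\T_d.
$$
Here $\cI$ runs over products of $d$ arcs and $\lambda$ is the Lebesgue measure. Koksma's inequality gives
\begin{equation}\label{eq:koksma}
S(x_1;N)\ll D_d(\vx;N).
\end{equation}

Weyl~\cite{Weyl} proved that $D_1(x;N)=o(N)$ for almost all $x$. The problem of finding the precise quantitative form of this theorem is surveyed in~\cite[Section~2]{ABT}. Let $\vartheta_d$ be the infimum of all $\vartheta$ such that, for every sequence of distinct integers,
$$
D_d(\vx;N)=O\bigl(N^{1/2}(\log N)^{\vartheta}\bigr)\qquad\text{for almost all }\vx\in\T_d.
$$
Erd\H{o}s and Koksma~\cite{ErKo} and Cassels~\cite{Cas} showed that $\vartheta_1\le5/2$, and their argument gives $\vartheta_d\le d+3/2$. An example of Berkes and Philipp~\cite{BePh} gives $\vartheta_d\ge1/2$. Baker~\cite{Bak} obtained the exponent $3/2+\eps$ for $d=1$ and {\it increasing\/} sequences. His bound is sometimes quoted for all sequences of distinct integers. However its proof rests on the Carleson--Hunt inequality, which fails when the frequencies are rearranged.

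The effect of rearrangements is itself an old question, which goes back to Ul'yanov~\cite{Ul}. A nondecreasing positive sequence $W(n)$ is called a {\it Weyl multiplier for the rearranged trigonometric system\/} if $\sum c_n\e(a_nx)$ converges almost everywhere whenever the integers $a_n$ are distinct and $\sum|c_n|^2W(n)<\infty$. By the Menshov--Rademacher theorem, see~\cite{KaSa}, one can take $W(n)=(\log 2n)^2$. The strongest result in the other direction known to us is due to Karagulyan~\cite{Kar}, and rules out $W(n)=o(\log n)$.

Here we determine $\vartheta_d$ for all $d$, and also the optimal power of the logarithm in Ul'yanov's question.

\subsection{Main results}

We start with the lower bound.

\begin{theorem}\label{thm:lower}
There is a permutation $(a_n)_{n\ge1}$ of $\N$ such that for almost all $x\in\T$ we have
$$
\limsup_{N\to\infty}\frac{|S(x;N)|\,(\log\log N)^{1/2}}{N^{1/2}(\log N)^{3/2}}=\infty.
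$$
\end{theorem}

Our second result shows that the supremum over boxes costs no further power of the logarithm.

\begin{theorem}\label{thm:upper}
Let $d\ge1$ and $\eps>0$. For any sequence of distinct integers and almost all $\vx\in\T_d$ we have
$$
D_d(\vx;N)\le N^{1/2}(\log N)^{3/2+\eps}
$$
for all sufficiently large $N$.
\end{theorem}

Together with~\eqref{eq:koksma}, these theorems give

\begin{cor}
For every $d\ge1$ we have $\vartheta_d=3/2$.
\end{cor}

The construction behind Theorem~\ref{thm:lower} also applies to series.

\begin{theorem}\label{thm:mult}
Let $W(n)$ be positive and nondecreasing, with
$$
W(n)=o\bigl((\log n/\log\log n)^2\bigr).
$$
Then there are a permutation $(a_n)_{n\ge1}$ of $\N$ and numbers $c_n\ge0$ such that $\sum c_n^2W(n)<\infty$, while $\sum c_n\e(a_nx)$ diverges almost everywhere.
\end{theorem}

In particular, we have

\begin{cor}
For $\vartheta\ge0$, the sequence $(\log 2n)^\vartheta$ is a Weyl multiplier for the rearranged trigonometric system if and only if $\vartheta\ge2$.
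\end{cor}

We do not know whether the factors $\log\log$ in Theorems~\ref{thm:lower} and~\ref{thm:mult} can be improved.

Our starting point is the method of Chen and Shparlinski~\cite{ChSh}. They complete a Weyl sum, observe that a large value persists on a small box, and count such boxes by a mean value theorem. We use completion to remove the dependence on the order of the $a_n$, and Section~\ref{sec:large} shows that almost nothing is lost at this step. The count of boxes then controls the supremum over arcs, but only for Fourier frequencies above a large power of $N$, see Lemma~\ref{lem:top}. In Sections~\ref{sec:primes}--\ref{sec:scales} we carry this information down to the frequencies which matter.

Several other ideas have earlier sources. Sorting frequencies by their prime factors is familiar from Montgomery and Vaughan~\cite{MoVa} and, for dilated sums, from Lewko and Radziwi\l\l~\cite{LeRa}. Relating the positions of large values under multiplication by primes, and lifting them to larger scales, comes from Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT} and Walsh~\cite{Wal}, see also Pilatte~\cite{Pil}. Ordering planar frequencies by direction also occurs in~\cite{Kar}, where it gives a maximal operator with $L^2$-norm of order $\log N$. Almost everywhere statements need a lower bound of weak type, which we obtain from a product of finite planes.

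\section{Preliminaries}

\subsection{Notation and conventions}

We write $U\ll V$, $V\gg U$ or $U=O(V)$ if $|U|\le CV$ for a constant $C$. The constants may depend on $d$, $\eps$ and the parameters $\gamma$, $A$ below, but never on the sequence $(a_n)$. The integer $N$ is always large in terms of these parameters.

We use $\|t\|$ for the distance from $t$ to $\Z$, and $\Omega(b)$ for the number of prime factors of $b$ counted with multiplicity. Probability and expectation are denoted by $\PP$ and $\E$. We put $\phi(t)=\exp(-\pi t^2)$.

For $H\ge1$, let $V_H$ be the de la Vall\'ee Poussin kernel on $\T$. It has degree $O(H)$, its Fourier coefficients equal $1$ on $[-H,H]$, and
$$
\|V_H\|_1\le3,\qquad V_H(t)\ll H(1+H\|t\|)^{-2}.
$$

\subsection{Completion method}

We use the following form of~\cite[Lemma~2.2]{ChSh}.

\begin{lemma}\label{lem:compl}
For complex $z_1,\ldots,z_N$ and $M\le N$ we have
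$$
\sum_{n=1}^Mz_n\ll\sum_{|h|\le N}\frac1{|h|+1}\left|\sum_{n=1}^Nz_n\e(hn/N)\right|.
$$
\end{lemma}

\begin{proof}
Expand the indicator function of $\{1,\ldots,M\}$ in the characters of $\Z/N\Z$. For $|h|\le N/2$ its $h$th coefficient is $O(1/(|h|+1))$.
\end{proof}

\subsection{Large incomplete sums}\label{sec:large}

For a finite ordered set $\cS$ of integer vectors, let $M_\cS(\vx)$ be the largest modulus of a sum of $\e(\va\cdot\vx)$ over an initial segment of $\cS$.

\begin{lemma}\label{lem:planes}
Let $k\ge2$, and let $Q$ be a product of distinct primes $p_1,\ldots,p_k\ge2k$. There is an ordered set $\cS\subseteq\{0,\ldots,Q-1\}^2$ with
$$
\int_{\T_2}M_\cS(\vx)\,d\vx\gg kQ.
$$
\end{lemma}

\begin{proof}
First consider one prime $p\ge3$. Let $\ell_0,\ldots,\ell_p$ be the lines through the origin in $\F_p^2$, put $\zeta=\e(1/(p+1))$, and define
$$
f_j(\vu)=\frac{\zeta^j}p\sum_{\va\in\ell_j^\perp\setminus\{0\}}\e(\va\cdot\vu/p)=\zeta^j\left(\mathbf 1_{\ell_j}(\vu)-\frac1p\right).
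$$
The sets $\ell_j^\perp\setminus\{0\}$ are disjoint. For $\vu\in\ell_i\setminus\{0\}$ we have
\begin{equation}\label{eq:line}
\sum_{j=0}^pf_j(\vu)=\zeta^i,\qquad f_i(\vu)=\left(1-\frac1p\right)\zeta^i,\qquad\sum_{j<i}f_j(\vu)=z(i)\zeta^i,
\end{equation}
where
$$
z(i)=\frac{1-\zeta^{-i}}{p(1-\zeta)}.
$$
The mean of $\operatorname{Im}z(i)$ over $i=0,\ldots,p$ is
\begin{equation}\label{eq:drift}
\frac1{2p}\cot\frac\pi{p+1}\ge\frac18.
\end{equation}

We attach an index $l$ to these objects when $p=p_l$, and identify $(\Z/Q\Z)^2$ with $\prod_l\F_{p_l}^2$. Order the functions $\prod_lf_{l,j_l}(\vu_l)$ lexicographically in $(j_1,\ldots,j_k)$. At least half of all points $\vu$ have $\vu_l\ne0$ for every $l$. For such a point, let $i_l$ be the index of the line containing $\vu_l$. We group the tuples preceding $(i_1,\ldots,i_k)$ by the first place where they differ from it. By~\eqref{eq:line}, the corresponding functions add up at $\vu$ to
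$$
\zeta_1^{i_1}\cdots\zeta_k^{i_k}\sum_{l=1}^kz_l(i_l)\prod_{m<l}\left(1-\frac1{p_m}\right).
$$
Each product over $m$ is at least $1/2$, and each $i_l$ is uniformly distributed. So by~\eqref{eq:drift} the modulus of this expression has mean at least $k/16$ over these points.

Our functions are combinations of disjoint sets of characters $\e(\va\cdot\vu/Q)$, with coefficients of modulus $1/Q$. We thus obtain an ordered subset of $\{0,\ldots,Q-1\}^2$ and coefficients $|c_\va|=1$ for which the largest modulus $M(\vx)$ of a partial sum of $\sum c_\va\e(\va\cdot\vx)$ satisfies
$$
\frac1{Q^2}\sum_{\vu}M(\vu/Q)\ge\frac{kQ}{32}.
$$
Every partial sum is reproduced by $V_Q(x_1)V_Q(x_2)$. Hence
$$
M(\vu/Q)\le\int_{\T_2}M(\vx)\,|V_Q(u_1/Q-x_1)V_Q(u_2/Q-x_2)|\,d\vx,
$$
and summing over $\vu$ gives $\int M\gg kQ$.

Finally, $\int M$ is a seminorm of the vector $(c_\va)$. Splitting this vector into four parts, we may assume that $0\le c_\va\le1$, at the cost of a factor $4$. By convexity we may then assume that $c_\va\in\{0,1\}$.
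\end{proof}

Next we trade measure for size by means of arithmetic progressions, in the spirit of~\cite{BePh}.

\begin{lemma}\label{lem:block}
There is an absolute constant $c>0$ with the following property. For large $N$ and $1\le Y\le N^{1/2}$ there is an ordered set $\cS$ of $N$ positive integers with
$$
\lambda\left(\left\{x\in\T:~M_\cS(x)>c\,(NY)^{1/2}\frac{\log N}{\log\log N}\right\}\right)\ge\frac cY.
$$
\end{lemma}

\begin{proof}
Let $k=\lfloor\log N/(20\log\log N)\rfloor$, and apply Lemma~\ref{lem:planes} with primes from $[2k,k^2]$. Then $Q\le N^{1/10}$, and we obtain $\cS_0$ with $\int M_{\cS_0}\ge4c_0kQ$ for an absolute $c_0>0$. For some $t\in\{1,2,4,\ldots\}$ we have
$$
\lambda(\{M_{\cS_0}>c_0tkQ\})\ge t^{-2},
$$
since otherwise the integral is at most $3c_0kQ$. As $M_{\cS_0}\le Q^2$, we have $t\ll Q$. So the integers
$$
K=\left\lfloor\frac{(NY)^{1/2}}{tQ}\right\rfloor,\qquad m=\left\lfloor\frac{t(N/Y)^{1/2}}Q\right\rfloor
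$$
are positive, and $Q^2Km\le N$.

Replace each $\va\in\cS_0$ by the run $(\va,1),\ldots,(\va,K)$. We have $|\sum_{h=1}^K\e(hy)|>K/2$ for $\|y\|\le1/(2K)$. Hence the new maximal sum exceeds $c_0tkQK/2$ on a subset of $\T_3$ of measure at least $1/(t^2K)$.

Now concatenate $m$ copies of this ordered set, in disjoint groups of variables. A sum over a segment is a difference of two initial sums. So, by independence, the resulting maximal sum exceeds $c_0tkQK/4\gg k(NY)^{1/2}$ on an open subset of $\T_{3m}$ of measure
$$
\gg\min\{1,m/(t^2K)\}\gg1/Y.
$$

Restrict to the curve $(x,gx,\ldots,g^{3m-1}x)$, which becomes equidistributed as the integer $g$ grows. For large $g$ the frequencies become distinct positive integers, and at least half of the above measure is retained. We append further positive integers until there are $N$ of them.
\end{proof}

\subsection{Distribution of large values}\label{sec:values}

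The rest of this section is needed only for Theorem~\ref{thm:upper}. We fix $0<\gamma<1/2$, distinct integers $a_1,\ldots,a_N$ and weights $|c_n|\le1$, and put
$$
\cL=\log N,\qquad B=\lfloor\cL^{\gamma/20}\rfloor,\qquad\eta=\cL^{-10}.
$$

We need to divide $x$ by primes. Let $\X$ be the compact group of homomorphisms $x:\Q\to\T$, with its Haar probability measure. A positive rational $\rho$ acts on $\X$ by $(\rho x)(t)=x(\rho t)$ and preserves the measure. Moreover $x(a_n)=a_nx(1)$, and $x(1)$ is uniformly distributed on $\T$.

For a trigonometric polynomial $\Phi$ we define
$$
F_\Phi(x,y)=N^{-1/2}\sum_{n=1}^Nc_n\Phi(x(a_n)+y),\qquad\cM(\Phi)=\int_\X\max_{y\in\T}|F_\Phi(x,y)|\,dx.
$$
Let $\cW(H,L)$ be the set of measurable functions $w$ on $\X\times\T$ with $\|w\|_2^2\le H$ and $\int_\T|w(x,y)|\,dy\le L$ for all $x$. We put
$$
\cN(\Phi;H,L)=\sup_{w\in\cW(H,L)}\left|\int_{\X\times\T}F_\Phi w\right|.
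$$

We say that $\Phi$ has {\it type\/} $(H,\Gamma)$ if
$$
\Phi(t)=\sum_{1\le h\le4H}b_h\e(ht),\qquad\sum_h|b_h|\le1,\qquad\max_h|b_h|\le\Gamma/H.
$$
In this case
\begin{equation}\label{eq:basic}
\cN(\Phi;H,L)\le\Gamma^{1/2}\qquad\text{and}\qquad\cM(\Phi)\ll\cN(\Phi;H,1).
\end{equation}
The first bound holds because $\|F_\Phi\|_2^2\le\|\Phi\|_2^2\le\Gamma/H$ by orthogonality. For the second, test against $V_{4H}(y(x)-y)$ times a unimodular function of $x$, where $y(x)$ is a point of maximum.

The next proof follows the argument of~\cite[Lemmas~2.4 and~2.5]{ChSh}.

\begin{lemma}\label{lem:top}
If $\Phi$ has type $(H,N)$ with $H\ge N^{20}$, then $\cM(\Phi)\le3N^{-1/2}$.
\end{lemma}

\begin{proof}
Divide $\T$ into $\lceil60HN\rceil$ equal arcs, and let $\cE$ be the union of those on which $|\Phi|$ reaches $1/N$. Since $|\Phi'|\le8\pi H$, we have $|\Phi|\ge1/(2N)$ throughout $\cE$. The mean value $\|\Phi\|_2^2\le N/H$ now shows that $\cE$ consists of $O(N^4)$ arcs. Hence $\lambda(\cE-\cE)\ll N^7/H$.

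Outside a set of $x$ of measure $O(N^9/H)$, no point $x(a_n-a_m)$ with $n\ne m$ lies in $\cE-\cE$. For such $x$ and any $y$, at most one of the points $x(a_n)+y$ lies in $\cE$, so $|F_\Phi(x,y)|\le2N^{-1/2}$. For the other $x$ we use $|F_\Phi|\le N^{1/2}$.
\end{proof}

\subsection{Products of random primes}\label{sec:primes}

A {\it cell\/} is a set $\cP$ of at least $\eta^2P$ primes from an interval $[P,(1+\eta)P)$, where $\exp(\cL^\gamma)\le P\le N$. We fix a cell. All random primes below are independent and uniform in $\cP$. Put
$$
\cA\Phi(t)=\E\,\Phi(pt),\qquad\text{so that}\qquad F_{\cA\Phi}(x,y)=\E\,F_\Phi(px,py).
$$
In particular $\cM(\cA\Phi)\le\cM(\Phi)$. If $\Phi$ has type $(H,\Gamma)$ and degree at most $3H$, where $H\le N$, then
\begin{equation}\label{eq:type}
\cA^j\Phi\text{ has type }(HP^j,\Gamma\cL^{23j}),\qquad0\le j\le\cL.
\end{equation}
Indeed, each frequency which occurs has at most $\cL^3$ prime factors, while $\#\cP\ge P\cL^{-20}$.

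Given a positive integer $k\le\cL/B$, we write
\begin{equation}\label{eq:T}
T=kB,\qquad\tau=\cL^{-T}.
\end{equation}
We often use that $\tau^{-C}\le P^k$ for any fixed $C$. If $\vp$ is a product of $a\le T$ random primes, then $P^a\le\vp\le2P^a$. For any product $b$ of primes from $\cP$ we have
\begin{equation}\label{eq:div}
\PP(b\mid\vp)\le(T/\#\cP)^{\Omega(b)}\le(\cL^{21}/P)^{\Omega(b)}\le b^{-1/2}.
\end{equation}

The following is a version of a well-known lemma of Vinogradov.

\begin{lemma}\label{lem:vin}
Let $\vp$ be as above, $\theta\in\R$, $\Delta\le P^{-k}$ and $\delta\ge\tau^{20}$. Suppose that $\PP(\|\vp\theta\|\le\Delta)\ge\delta$. Then there is a reduced fraction $c/b$ such that $\beta/u=c/b$ for all integers $u,\beta$ with $1\le u\le2P^a$ and $|u\theta-\beta|\le\Delta$. Moreover, $b$ is a product of primes from $\cP$ and $b\le\delta^{-2}$.
\end{lemma}

\begin{proof}
The parallelogram $|u|\le2P^a$, $|u\theta-\beta|\le\Delta$ has area $8P^a\Delta$. By~\eqref{eq:div} it contains $n\ge\tau^{41}P^a$ integer points. If these were not collinear, their convex hull would have area at least $(n-2)/2\ge n/6$, which is too large. So they lie on a line through the origin, of slope $c/b$ say. Then $\PP(b\mid\vp)\ge\delta$, and we apply~\eqref{eq:div} again.
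\end{proof}

We also need to glue together partial functions which nearly agree. We use a plurality vote, as is usual in direct product testing, see~\cite{DiSt}.

\begin{lemma}\label{lem:agree}
Let $0\le r\le T$ be an integer. Let $\cF$ be a nonempty family of partial functions $f$ on $\cP$, with $f(p)\in\Z/p\Z$, any two of which differ at no more than $r$ points of their common domain. Then there is a function $\sigma$ on $\cP$ with the following property. If $\cS=\{p_1,\ldots,p_T\}$ is formed by $T$ random primes and
$$
Z=\max_{f\in\cF}\#\{p\in\cS:~f(p)\text{ is defined and }f(p)\ne\sigma(p)\},
$$
then $\E\,u^Z\le\exp(4uT(r/T)^{1/6})$ for all $u\ge1$.
\end{lemma}

\begin{proof}
If $r=0$, take a common extension. Otherwise let $\delta=(r/T)^{1/6}$. For each set $\cS$, choose members of $\cF$ one after another for as long as possible, each defined at more than $\delta T$ points of $\cS$ not covered before. At most $1/\delta$ are chosen. Let $g_\cS$ give each covered point the value of the first member which covers it. Any two functions $g_\cS$, $g_{\cS'}$ differ at no more than $r/\delta^2=\delta^4T$ points. For any $\sigma$ we have
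$$
Z\le\delta T+r/\delta+\#\{p\in\cS:~g_\cS(p)\text{ is defined and }g_\cS(p)\ne\sigma(p)\}.
$$

Fix $p_1=p$. Let $G_\ell(p_2,\ldots,p_T)$ be the indicator function of the event $g_\cS(p)=\ell$, and let $\pi_\ell=\E\,G_\ell$. Choose $\sigma(p)$ to maximise $\pi_\ell$, and put $e(p)=\sum_{\ell\ne\sigma(p)}\pi_\ell$. Then $\E Z\le2\delta T+T\,\E\,e(p)$.

Form $\cS'$ by keeping each $p_i$ with probability $\delta^2$ and resampling it otherwise. The associated averaging operator $J$ fixes constants, and its spectrum on functions of mean zero lies in $[0,\delta^2]$. Given that $p_1=p$ is kept, the probability that $g_\cS(p)$ and $g_{\cS'}(p)$ are defined and different is
$$
\Bigl\langle\sum_\ell G_\ell,J\sum_\ell G_\ell\Bigr\rangle-\sum_\ell\langle G_\ell,JG_\ell\rangle\ge\Bigl(\sum_\ell\pi_\ell\Bigr)^2-\sum_\ell\pi_\ell^2-\delta^2\ge e(p)^2-\delta^2.
$$
We sum over the $T$ indices. The expected number of repetitions among the $p_i$ is at most $T^2/\#\cP\le1\le\delta^4T$, so
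$$
\delta^2T\bigl(\E\,e(p)^2-\delta^2\bigr)\le2\delta^4T.
$$
Hence $\E Z\le(2+\sqrt3)\delta T\le4\delta T$.

Let $Z_i$ be the value of $Z$ with $p_i$ omitted. Then $0\le Z-Z_i\le1$ and $\sum_i(Z-Z_i)\le Z$. By~\cite[Theorem~6.12]{BLM}, a nonnegative function of independent variables with these two properties satisfies $\E\,u^Z\le\exp((u-1)\E Z)$.
\end{proof}

\subsection{Choice of representatives}

To multiply $y\in\T$ by a rational number we must choose a real representative. Given an integer-valued function $\ell$ on $\X\times[0,1)$, we say that the variable $y$ in $w(x,y)$ {\it lies over\/} $x$, and we write $\tilde y=y+\ell(x,y)$.

We consider random fractions $\rho=\vp/\vq$ and $\rho'=\vp'/\vq'$, where $\vp,\vq,\vp',\vq'$ are products of $j+b$, $b$, $j+b'$, $b'$ random primes. One of these samples is called {\it repeated\/} if another sample has the same value. For $\beta\in\Z$, let $\nu(\beta)$ be the number of samples which are repeated, or which belong to $\vp$ or $\vp'$ and do not divide $\beta$.

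\begin{lemma}\label{lem:lift}
Let $k$ and $T$ be as in~\eqref{eq:T}, let $\log H\le3\cL^2$ and let $w\in\cW(H,e^T)$. There is a measurable choice of $\ell$ such that, whenever $j+b+b'\le T$ and $H_j=HP^{-j}\ge P^{10k}$, we have
\begin{multline*}
\E\int_\X\int_0^1\!\!\int_0^1|w(x/\rho,y)w(x/\rho',y')|\\
\times\sum_{\beta\in\Z}\phi\bigl(H_j(\rho\tilde y-\rho'\tilde y'-\beta)/2\bigr)B^{\nu(\beta)}\,dy\,dy'\,dx\le e^{O(k)}.
\end{multline*}
\end{lemma}

\begin{proof}
Put $W=e^{-T}|w|$, $\Delta=P^{-9k}$ and $Q=\tau^{-4}$. Let $\kappa$ be the least integer with $P^\kappa\ge Q^{70}$, and let $r=\kappa-1$. Then $\kappa\le k$ and $r\le TB^{-18}$, so $\cL^r\le e^k$. The letters $v$ and $v_*$ denote products of $\kappa$ primes from $\cP$.

\smallskip
{\it Step 1. Short lists.\/}
Let $\fM\subseteq\T$ be the set of points within $6\Delta$ of a fraction with denominator at most $Q$. For $\xi\in\X$, let $m_\xi$ be the measure $d\PP(v)\,W(v\xi,y)\,dy$ on pairs $(v,y)$. Its mass is at most $1$. Define
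$$
\cV(\xi)=\bigl\{z\in\T:~m_\xi(\{(v,y):~vz-y\in\fM\})\ge\tau\bigr\}.
$$

Among any $\lceil2/\tau\rceil$ points of $\cV(\xi)$ there are two, say $z$ and $z'$, whose defining sets overlap in measure at least $\tau^2/5$. Then for some positive integer $n\le Q^2$ we have
$$
\PP\bigl(\|vn(z-z')\|\le12Q^2\Delta\bigr)\ge Q^{-3}.
$$
By Lemma~\ref{lem:vin}, $z-z'$ is within $12Q^2\Delta$ of a fraction with denominator at most $Q^8$. Taking a maximal subset with no such pair, we cover $\cV(\xi)$ by at most $Q^{17}$ arcs of length $P^{-8k}$.

Call $v$ {\it ambiguous\/} at $\xi$ if two points of $\cV(\xi)$ differ by a reduced fraction with denominator $v$. Distinct fractions with denominators at most $2P^\kappa$ are at least $P^{-2k}/4$ apart. So each ordered pair of arcs accounts for at most one $v$, and by~\eqref{eq:div}
\begin{equation}\label{eq:amb}
\PP(v\text{ is ambiguous at }\xi)\le Q^{34}P^{-\kappa/2}\le\tau.
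\end{equation}

\smallskip
{\it Step 2. Definition of $\ell$.\/}
Let $\cF(x,y)$ consist of the partial functions $f$ with the following property. For every product $v$ of $\kappa$ distinct primes from the domain of $f$, the number $v$ is not ambiguous at $x/v$, and
$$
(y+f(v))/v\in\cV(x/v).
$$
Here $f(v)\bmod v$ is given by the Chinese remainder theorem.

Two members cannot differ at $\kappa$ primes, since the product of these primes would be ambiguous. So Lemma~\ref{lem:agree} provides a function $\sigma$, and we choose $\ell(x,y)\equiv\sigma(p)\pmod p$ for all $p\in\cP$. There are finitely many possible families, so this can be done measurably. Let $Z(x,y;\vp)$ be the quantity of that lemma for the set of prime factors of $\vp$. Since $(r/T)^{1/6}\le B^{-3}$, we have
\begin{equation}\label{eq:Z}
\E\,B^{2Z(x,y;\vp)}\le e^{4k}\qquad\text{for all }x,y.
\end{equation}

\smallskip
{\it Step 3. Removal of exceptional sets.\/}
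We measure configurations of all the variables by
$$
d\PP\,dx\,W(x/\rho,y)\,dy\,W(x/\rho',y')\,dy'.
$$
As $\nu\le2T$, a set of measure $O(2^T\tau)$ contributes $O(1)$ to our integral. So do the terms with $|\rho\tilde y-\rho'\tilde y'-\beta|>\Delta$, because $H_j\Delta\ge P^k$. At most one $\beta$ remains, and if one does we speak of a {\it collision\/}.

The probability that at least $\kappa$ samples coincide with earlier ones is at most $(4T^2/\#\cP)^\kappa\le\tau$. So we may assume that at most $2r$ samples are repeated.

For a collision, define $f$ on the non-repeated primes of $\vp$ by
$$
f(p)\equiv\ell(x/\rho',y')+\beta/\rho'\pmod p.
$$
It differs from $\ell(x/\rho',y')$ exactly when $p\nmid\beta$. We claim that $f\in\cF(x/\rho',y')$ outside a set of measure $O(2^T\tau)$.

Fix $\kappa$ of the positions in $\vp$, in one of at most $2^T$ ways. Let $v$ be the product of the primes there, write $\rho=v\rho_1$, and substitute $x=v\rho'\xi$. Then $y$ lies over $\rho'\xi/\rho_1$, so $\alpha=\rho_1\tilde y$ does not involve $v$. When the other variables are fixed, $(v,y')$ is distributed according to $m_\xi$, and it gives a collision if
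$$
\|v\alpha-\rho'\tilde y'\|\le\Delta.
$$

Take a second pair $(v_*,y_*)$, distributed according to $m_\xi$, and put
$$
\theta=(v_*\tilde y'-v\tilde y_*)/\vq'.
$$
Call $(v_*,y_*)$ {\it accidental\/} if $\|\vp'\theta\|\le P^{-k}$, although this inequality has probability less than $\tau^2$ for an independent copy of $\vp'$. The number $\theta$ involves neither $y$ nor $\vp'$. Integrating first in $y$ and then in $\vp'$, we see that this event has total measure at most $\tau^2$.

We now discard the collisions for which one of the following holds:
\begin{itemize}
\item $v$ is ambiguous at $\xi$;
\item the colliding pairs $(v_*,y_*)$ have $m_\xi$-measure less than $2\tau$;
\item the accidental pairs $(v_*,y_*)$ have $m_\xi$-measure more than $\tau$.
\end{itemize}
By~\eqref{eq:amb}, Fubini's theorem and Markov's inequality, these sets have measure at most $\tau$, $2\tau$ and $\tau$, respectively.

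Consider a remaining collision in which the primes of $v$ are not repeated. Choose $t\in\Z$ with $t\vp'\equiv\beta\pmod v$, and put $z=(\tilde y'+t\vq')/v$. Then
$$
z\equiv(y'+f(v))/v\pmod1\qquad\text{and}\qquad\|\rho'z-\alpha\|\le\Delta/v.
$$
The colliding pairs $(v_*,y_*)$ which are not accidental have measure at least $\tau$. For each of them there is $\beta_*\in\Z$ with
$$
|\rho'(v_*z-\tilde y_*)-\beta_*|\le3\Delta.
$$
Multiplying by $v$, we obtain $|\vp'\theta-(v\beta_*-v_*t\vp')|\le P^{-k}$. Lemma~\ref{lem:vin} with $\delta=\tau^2$ shows that $v\beta_*/\vp'$ has denominator at most $Q$. Since $\gcd(v,\vp')=1$, the same holds for $\beta_*/\rho'$. As $\rho'\ge1/2$, this gives $v_*z-y_*\in\fM$. Therefore $z\in\cV(\xi)$, which proves the claim.

The same argument applies with the two sides exchanged. So for all collisions which have not been discarded,
\begin{equation}\label{eq:nu}
\nu(\beta)\le2r+Z(x/\rho',y';\vp)+Z(x/\rho,y;\vp').
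\end{equation}

\smallskip
{\it Step 4. A mean square estimate.\/}
The kernel $K(t)=\sum_\beta\phi(H_j(t-\beta)/2)$ is nonnegative and positive definite. We insert~\eqref{eq:nu}, extend the integral to all configurations, and apply the Cauchy--Schwarz inequality for this kernel. By~\eqref{eq:Z} and symmetry, it is enough to prove the following for fixed $\vp'$ and $g=|w|B^{Z(\cdot,\cdot\,;\vp')}$:
\begin{equation}\label{eq:ms}
\int_\X\int_0^1\!\!\int_0^1g(x,y)g(x,y')\,\E K(\rho(\tilde y-\tilde y'))\,dy\,dy'\,dx\ll\frac{\cL^{25r}}H\|g\|_2^2+1.
\end{equation}
Note that $\int g\,dy\le(eB)^T\le\tau^{-1/2}$.

Fix $\vq$ and put $\theta=(\tilde y-\tilde y')/\vq$. If $\PP(\|\vp\theta\|\le\Delta)<\tau$, then the mean of $K(\vp\theta)$ is $O(\tau)$. Otherwise Lemma~\ref{lem:vin} gives a fraction $c/n$ with $n\le\tau^{-2}<P^\kappa$. Thus $n$ belongs to the set $\cB$ of products of at most $r$ primes from $\cP$. Since $H_j\rho\ge H/2$, the mean of $K(\vp\theta)$ is then at most
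$$
O(\tau)+\PP(n\mid\vp)\,\phi\bigl(H(\tilde y-\tilde y'-\vq c/n)/4\bigr).
$$
In both cases~\eqref{eq:div} gives
$$
\E K(\rho(\tilde y-\tilde y'))\ll\tau+\cL^{22r}\sum_{n\in\cB}\frac1n\sum_{c\in\Z}\phi\bigl(H(y-y'-c/n)/4\bigr).
$$

As a function of $y-y'$, the double sum has $h$th Fourier coefficient
$$
\frac4H\,\phi(4h/H)\,\#\{n\in\cB:~n\mid h\}.
$$
For $h\ne0$ the last factor is at most $(1+\log|h|)^r$, so the coefficient is $O(\cL^{3r}/H)$. For $h=0$ the coefficient is at most $4(2P)^r/H\le\tau\cL^{-22r}$. Parseval's identity now yields~\eqref{eq:ms}.
\end{proof}

\subsection{Comparison of scales}\label{sec:scales}

Given $\Phi$ and $H$, we abbreviate
$$
\cN_i(L)=\cN(\cA^i\Phi;HP^i,L).
$$
Lemma~\ref{lem:lift} allows us to treat the average over the dilations by $p/q$ almost as a self-adjoint operator. A spectral cutoff then bounds $\cN_k$ by a small multiple of $\cN_0$ and by terms from much larger scales.

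\begin{lemma}\label{lem:filter}
Let $k\le m$ and $\omega\ge4$ be positive integers and let $L\ge1$, with
$$
kB\le\cL\qquad\text{and}\qquad m\omega+k\omega^2+\log L\le kB/1000.
$$
Let $\Phi$ have degree at most $4H$, where $H\ge P^{2k\omega^2}$ and $\log H\le2\cL^2$. Then, for an absolute constant $C$,
$$
\cN_k(L)\le(C/\omega)^{k/2}\cN_0(Le^{4m\omega})+e^{2k}\sum_{b\ge m}\frac{(4m\omega)^b}{b!}\cN_{k+b}(L).
$$
\end{lemma}

\begin{proof}
Let $w\in\cW(HP^k,L)$, and choose $\ell$ by Lemma~\ref{lem:lift} with $HP^k$ in place of $H$. Put $n=k\omega^2$. For $0\le j\le n+k$ we have $H_j=HP^{k-j}\ge P^{10k}$.

Let $\rho$ be a quotient of $j+b$ random primes by $b$ random primes. Define a family $\mu_{j,b}$ of complex measures on $\T$, indexed by $x\in\X$, by
$$
\int_\T f\,d\mu_{j,b}^x=\E\int_0^1f(\rho\tilde y)\,w(x/\rho,y)\,dy.
$$
On such families we use the positive semidefinite form
$$
\langle\mu,\mu'\rangle_j=\int_\X\int_\T\int_\T\sum_{\beta\in\Z}\phi(H_j(y-y'-\beta))\,d\mu^x(y)\,d\overline{\mu'^x}(y')\,dx,
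$$
with seminorm $\|\cdot\|_j$. Let $\Lambda$ be the linear functional defined on monomials in three variables $U$, $S$, $S'$ by
$$
\Lambda(U^jS^bS'^{b'})=\langle\mu_{j,b},\mu_{j,b'}\rangle_j,\qquad j\le n+k.
$$
These values are $O(L^2)$, so $\Lambda$ extends to series with absolutely summable coefficients.

\smallskip
{\it Step 1. Differences are small.\/}
Let $\Pi$ be a product of $l\le T$ factors, at most $n+k$ of which involve $U$. Suppose that $s$ of the factors are differences of two variables and the others are single variables. We claim that
\begin{equation}\label{eq:diff}
|\Lambda(\Pi)|\le e^{O(k)}(2/B)^s.
\end{equation}

Attach random primes $p_t,q_t$ to the $t$th factor. When $\Pi$ is expanded, put $g_t=1$, $1/q_t$ or $1/p_t$ according as $U$, $S$ or $S'$ is chosen from this factor, and let $g=\prod g_t$. The value of $\Lambda$ on the resulting monomial can be computed with
$$
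\rho=g\prod p_t,\qquad\rho'=g\prod q_t.
$$
After the substitution $x\mapsto gx$, the variables $y$ and $y'$ lie over $x/\prod p_t$ and $x/\prod q_t$, whichever monomial is chosen. Put $\theta=\tilde y\prod p_t-\tilde y'\prod q_t$. The kernel becomes
$$
\sum_{\beta\in\Z,\ g\beta\in\Z}\phi(e^uz_\beta),\qquad z_\beta=HP^{k-l}(\theta-\beta),\quad e^u=gP^{l-j}.
$$
Here $u=\sum u_t$, where $u_t\in[-\eta,0]$ depends only on the primes and the choice at the $t$th factor.

Fix $\beta$. Call a factor {\it free\/} if $p_t$ and $q_t$ are not repeated and both divide $\beta$. The condition $g\beta\in\Z$ does not depend on the choices at free factors. When it holds, at most $\nu(g\beta)$ factors are not free, because the primes in $1/g$ divide $\beta$.

Suppose that $s'$ of the differences are free. Summing over the choices at these factors produces an $s'$-fold finite difference of $u\mapsto\phi(e^uz_\beta)$, with steps at most $\eta$. For complex $|u|\le1/4$ we have $|\phi(e^uz_\beta)|\le\phi(z_\beta/2)$. By Cauchy's estimate, this difference has modulus at most
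$$
(5T\eta)^{s'}\phi(z_\beta/2)\le B^{\nu(g\beta)-s}\phi(e^uz_\beta/2),
$$
where $g$ and $u$ correspond to any one of the choices involved. Applying Lemma~\ref{lem:lift} to each of the $2^s$ monomials, we obtain~\eqref{eq:diff}.

\smallskip
{\it Step 2. A sum of squares.\/}
For an entire function $G(t)=\sum G_bt^b$, write $\mu_j[G]=\sum_bG_b\mu_{j,b}$. Let $\sigma$ be real with $|\sigma|\le m\omega$. By the binomial theorem,
\begin{multline*}
\sum_{j=0}^{n+k}\binom{n+k}j\left(\frac2\omega\right)^j\bigl\|\mu_j[(1-t/\omega)^{n+k-j}e^{i\sigma t}]\bigr\|_j^2\\
=\Lambda\left(\left(1+\frac{SS'}{\omega^2}+\frac{U-S}\omega+\frac{U-S'}\omega\right)^{n+k}e^{i\sigma(S-S')}\right).
\end{multline*}
The terms of degree more than $T/2$ in the exponential series contribute
$$
\ll L^23^{n+k}\sum_{l>T/2}\frac{(2m\omega)^l}{l!}\ll1.
$$
By~\eqref{eq:diff}, the other terms contribute at most
$$
e^{O(k)}\left(1+\frac1{\omega^2}+\frac4{B\omega}\right)^{n+k}e^{2m\omega/B}=e^{O(k)}.
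$$
Keeping only the term $j=k$ on the left, and using $\binom{n+k}k\ge\omega^{2k}$, we derive
\begin{equation}\label{eq:gain}
\bigl\|\mu_k[(1-t/\omega)^ne^{i\sigma t}]\bigr\|_k^2\le e^{O(k)}\omega^{-k}.
\end{equation}

\smallskip
{\it Step 3. The cutoff.\/}
Write $(1-\omega^{-2}\arcsin u)^{-n}=\sum_{l\ge0}\alpha_lu^l$. Then $\alpha_l\ge0$, and taking $u=1$ shows that $\sum\alpha_l\le e^{2k}$. Define
$$
G(t)=(1-t/\omega)^n\sum_{l<m}\alpha_l\sin^l(\omega t).
$$
For small $t$ the complete series would give $1$, so $G(t)=1+\sum_{b\ge m}G_bt^b$. Also $G$ is a combination of the functions in~\eqref{eq:gain}, with coefficients of total modulus at most $e^{2k}$. Hence
$$
|G_b|\le e^{2k}(2m\omega)^b/b!\qquad\text{and}\qquad\|\mu_k[G]\|_k^2\le e^{O(k)}\omega^{-k}.
$$

Put
$$
I_b=\int_\X\int_\T F_\Phi(x,y)\,d\mu_{k,b}^x(y)\,dx=\E\int_\X\int_0^1F_{\cA^{k+b}\Phi}(x/\vq,\tilde y/\vq)\,w(x,y)\,dy\,dx,
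$$
where $\vq$ is a product of $b$ random primes. The quantity to be estimated is
$$
I_0=\sum_{b\ge0}G_bI_b-\sum_{b\ge m}G_bI_b.
$$

The map $y\mapsto\tilde y/\vq\bmod1$ is injective and divides measure by $\vq$. So it carries $w$ to a function with the same fibre masses and with squared $L^2$-norm $\vq\|w\|_2^2\le2^bHP^{k+b}$. Thus $|I_b|\le2^b\cN_{k+b}(L)$, which deals with the second sum.

The first sum equals $\int F_\Phi w'$, where $w'(x,\cdot)=\mu_k[G]^x*V_{4H}$. The kernel of $\langle\cdot,\cdot\rangle_k$ has Fourier coefficients $\phi(h/H)/H$. Therefore, for a suitable $C\ge9$,
$$
\|w'\|_2^2\le(C/\omega)^kH\qquad\text{and}\qquad\int_\T|w'|\,dy\le3Le^{2k+2m\omega}.
$$
So $(\omega/C)^{k/2}w'\in\cW(H,Le^{4m\omega})$, and the result follows.
\end{proof}

We now descend from the range of Lemma~\ref{lem:top}. Put $R=\lfloor B^{1/4}\rfloor$.

\begin{lemma}\label{lem:descent}
There is $c_\gamma>0$, depending only on $\gamma$, with the following property. Let $\Phi$ have type $(H,e^R)$ and degree at most $3H$, where $P^{B/2}\le H\le N$. Then for $1\le L\le\exp(R^2)$ we have
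$$
\cN_1(L)\le\cL^{-c_\gamma}\cN_0\bigl(L\exp(R^{3/2})\bigr)+e^{-R}.
$$
\end{lemma}

\begin{proof}
Let $J=\max\{R,\lceil20\cL/\log P\rceil\}$, so that $J\ll\cL^{1-\gamma}$. By~\eqref{eq:type}, Lemma~\ref{lem:top} applies to $\cA^J\Phi$. Hence for every $L$,
\begin{equation}\label{eq:top}
\cN_i(L)\le L\cM(\cA^J\Phi)\le3LN^{-1/2},\qquad i\ge J.
\end{equation}

Suppose that for some $I\ge R$ and some fixed $0<c\le\gamma/1000$ we have
\begin{equation}\label{eq:ind}
\cN_i(e^{Ri})\le\cL^{-ci},\qquad I\le i<J.
\end{equation}
This is vacuous for $I=J$. Put $\omega=\lfloor\cL^{c/2}\rfloor$, so that $\omega^{10}\le R$. If $I\le m\le RJ$, $k\le m$, $\log L\le Rm$ and $i\ge0$, then
\begin{equation}\label{eq:tail}
e^{2k}\sum_{b\ge m}\frac{(4m\omega)^b}{b!}\cN_{i+b}(L)\le\omega^{-m/2}.
\end{equation}
Indeed, by~\eqref{eq:ind} a summand with $i+b<J$ is at most $(4e/\omega)^b$. By~\eqref{eq:top} the other summands add up to at most $3Le^{4m\omega}N^{-1/2}\le\omega^{-m}$, since $R^2J=o(\cL)$.

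Now let $\max\{R,I/R\}\le j<J$, and put $m=Rj$ and $k=\lceil j/\omega^3\rceil$. Starting with $L=e^{Rj}$, we apply Lemma~\ref{lem:filter} to $\cA^{i-k}\Phi$ for $i=j,j-k,\ldots$, as long as $i>j/\log\cL$. There are at most $\omega^3$ steps, so throughout we have $\log L\le Rj+4m\omega^4\le Rm$. The hypotheses of the lemma hold because
$$
i-k\ge2k\omega^2,\qquad kB\le JB\le\cL,\qquad3Rm\le3R^2\omega^3k\le kB/1000.
$$
We stop at an index $i\le j/\log\cL$, where $\cN_i\le e^{12j}$ by~\eqref{eq:basic} and~\eqref{eq:type}. Together with~\eqref{eq:tail}, this gives
$$
\cN_j(e^{Rj})\le(C/\omega)^{j/4}e^{12j}+\omega^{3-m/2}\le\cL^{-cj/11}.
$$

Thus~\eqref{eq:ind} holds with $\max\{R,I/R\}$ and $c/11$ in place of $I$ and $c$. After at most $\lceil100/\gamma\rceil$ repetitions we reach $I=R$, with $c$ depending only on $\gamma$. It remains to apply Lemma~\ref{lem:filter} and~\eqref{eq:tail} once more, with $k=1$ and $m=R$.
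\end{proof}

We iterate Lemma~\ref{lem:descent} over $s$ cells, starting with $L=1$. This is allowed since $sR^{3/2}\le R^2$ and $\cL^{23s}\le e^R$ for fixed $s$. Using~\eqref{eq:basic} at both ends, we obtain:

\begin{cor}\label{cor:key}
Let $A>0$ and $s=\lceil A/c_\gamma\rceil$. Let $\cA_1,\ldots,\cA_s$ be the operators of cells with parameters $P_1\le\cdots\le P_s$. If $\Phi$ has type $(H,1)$ and degree at most $2H$, where $P_s^{B/2}\le H\le N/(P_1\cdots P_s)$, then
$$
\cM(\cA_1\cdots\cA_s\Phi)\ll\cL^{-A}.
$$
\end{cor}

\section{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:mult}}

Both proofs use the same construction. Suppose that $1\le Y_k\le N_k^{1/2}$ and $\sum1/Y_k=\infty$. Let $\cS_k$ be the ordered set given by Lemma~\ref{lem:block} for $N_k$ and $Y_k$, and let $\cE_k\subseteq\T$ be the corresponding set of large values.

We list the dilated blocks $g_k\cS_k$ one after another, and after each block we insert the least unused positive integer. If $g_k$ exceeds all integers used earlier, the result is a permutation of $\N$.

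For measurable $\cE,\cE'\subseteq\T$ we have
$$
\lambda(\{x\in\cE':~gx\in\cE\})\to\lambda(\cE')\lambda(\cE)\qquad\text{as }g\to\infty.
$$
So we may choose $g_k$ so large that the event $g_kx\in\cE_k$ has conditional probability at least $c/(2Y_k)$ on each atom of positive measure generated by the earlier events. Since $\sum1/Y_k=\infty$, almost every $x$ satisfies $g_kx\in\cE_k$ for infinitely many $k$. For each such $k$, the sum of $\e(a_nx)$ over some initial segment of the $k$th block has modulus more than
\begin{equation}\label{eq:segment}
c\,(N_kY_k)^{1/2}\frac{\log N_k}{\log\log N_k}.
\end{equation}

For Theorem~\ref{thm:lower} we take $N_k=2^k$ and $Y_k=k\log k\log\log k$ for large $k$. At one of the two ends of the segment we find $N$ with $2^k\ll N\ll2^k$ and
$$
|S(x;N)|\gg2^{k/2}k^{3/2}(\log k)^{-1/2}(\log\log k)^{1/2},
$$
which gives the result.

For Theorem~\ref{thm:mult} we take $Y_k=1$. We let $N_k$ grow so fast that the $k$th block ends before the index $2N_k$ and
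$$
W(2N_k)\le2^{-k}(\log N_k/\log\log N_k)^2.
$$
Put $c_n=N_k^{-1/2}\log\log N_k/\log N_k$ on the $k$th block and $c_n=0$ elsewhere. Then $\sum c_n^2W(n)\le\sum2^{-k}$. By~\eqref{eq:segment}, the partial sums of $\sum c_n\e(a_nx)$ fail the Cauchy criterion for almost all $x$.

\section{Proof of Theorem~\ref{thm:upper}}

We may assume that $\eps<1$. Put $\gamma=\eps/(4d)$ and $A=d+2$, and let $s$ be as in Corollary~\ref{cor:key}. With $\delta=N^{-1/2}$, define
$$
\Psi(t)=\sum_{h\ge1}\psi(h)\e(ht),\qquad\psi(h)=\frac1h\left(\frac{\sin\pi\delta h}{\pi\delta h}\right)^2.
$$
Note that $0\le\psi(h)\le1/h$, $\psi'(h)\ll h^{-2}$ and $\sum_{h>N}\psi(h)\ll1$.

Lengthen or shorten an arc by $\delta$ at each end, allowing it to become the whole circle or empty. Convolving with the triangular probability density on $[-\delta,\delta]$ gives a majorant or a nonnegative minorant of the original indicator function. It equals the length of the arc plus $O(\delta)$, plus bounded multiples of four functions $\Psi(\pm t+y)$, with the first part independent of $t$. Multiplying over the coordinates, we obtain for all $M\le N$
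\begin{equation}\label{eq:smooth}
D_d(\vx;M)\ll N^{1/2}+\sum\max_{\vy}\left|\sum_{n=1}^M\prod_{i\in\cI}\Psi(\pm a_nx_i+y_i)\right|.
\end{equation}
The outer sum is over nonempty $\cI\subseteq\{1,\ldots,d\}$ and all choices of signs.

\begin{lemma}\label{lem:split}
We can write $\Psi=\Psi_0+\Psi_1$, where the Fourier coefficients of $\Psi_0$ are supported on $\N$ and have total modulus $O(\cL^{2\gamma})$, and where
$$
\int_\T\max_y\left|\sum_{n=1}^Nc_n\Psi_1(a_nx+y)\right|dx\ll N^{1/2}\cL^{-d}
$$
uniformly in the weights $|c_n|\le1$.
\end{lemma}

\begin{proof}
Let $P_0=\exp(\cL^\gamma)$. Consider the $O(\cL/\eta)$ intervals $[P,(1+\eta)P)$ with $P=P_0(1+\eta)^i\le N$, $i\ge0$. Call an interval {\it rich\/} if its primes form a cell.

Call $h$ {\it regular\/} if $h=p_1\cdots p_sm$, where the primes $p_i$ lie in rich intervals with left ends $P_1<\cdots<P_s$, the integer $m$ has no prime factor in $[P_0,(1+\eta)P_s)$, and
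$$
P_s^B\le m\le N/(P_1\cdots P_s).
$$
Such a representation is unique, and $h\le2N$. Define
$$
\Psi_1(t)=\sum_{h\text{ regular}}\psi(P_1\cdots P_sm)\e(ht).
$$

Splitting $m$ into dyadic ranges $[H,2H)$, we write $\Psi_1$ as a sum of terms
$$
\frac{\#\cP_1\cdots\#\cP_s}{P_1\cdots P_s}\,\cA_1\cdots\cA_s\Phi,
$$
with $\Phi$ as in Corollary~\ref{cor:key}. The numerical factors add up to $O(\cL(\log\cL)^s)$, which is $O(\cL^2)$. This gives the bound for $\Psi_1$.

Regular $h$ contribute $O(\eta\cL)$ to the total modulus of the coefficients of $\Psi_0=\Psi-\Psi_1$, and the other $h>N$ contribute $O(1)$. If $h\le N$ is not regular, then it has one of the following:
\begin{itemize}
\item a prime factor in an interval which is not rich;
\item two prime factors, possibly equal, in the same interval;
\item fewer than $s$ prime factors in $[P_0,h^{1/(2B)})$.
\end{itemize}
Indeed, otherwise its $s$ smallest prime factors from $P_0$ onwards give the required representation.

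In the first two cases the sum of $1/h$ is $O(\cL\cdot\cL\eta^{-1}\cdot\eta^2)=O(1)$. In the third case we consider $O(\log\cL)$ ranges $U\le h<U^2$. By Mertens' estimates, the sum of $1/h$ over one range is at most
$$
\prod_{p<P_0}\left(1-\frac1p\right)^{-1}\prod_{U^{1/(2B)}\le p<U^2}\left(1-\frac1p\right)^{-1}\Bigl(1+\sum_{p\le N}\frac1p\Bigr)^s\ll\cL^\gamma B(\log\cL)^s.
$$
The total is $O(\cL^{2\gamma})$.
\end{proof}

We return to~\eqref{eq:smooth}. Write each product as a product of copies of $\Psi_0$, plus at most $d$ products in which one factor is $\Psi_1$ and the others are $\Psi$ or $\Psi_0$. Let $E_0(\vx)$ and $E_1(\vx)$ be the two contributions, maximised over $M\le N$.

In $E_0$ we expand all factors in Fourier series. For any nonzero integer vector $\mathbf h$, Lemma~\ref{lem:compl} and orthogonality show that $\max_{M\le N}|S(\mathbf h\cdot\vx;M)|$ has $L^2$-norm $O(N^{1/2}\cL)$. Hence
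$$
\|E_0\|_2\ll N^{1/2}\cL^{1+2d\gamma}=N^{1/2}\cL^{1+\eps/2}.
$$

In $E_1$ we apply Lemma~\ref{lem:compl} and expand all factors except $\Psi_1(\pm a_nx_i+y_i)$. This costs a factor $O(\cL^d)$, and leaves complete sums with unimodular weights which do not depend on $x_i$ or $\vy$. By Lemma~\ref{lem:split},
$$
\|E_1\|_1\ll N^{1/2}.
$$

Therefore
$$
\lambda\Bigl(\Bigl\{\vx\in\T_d:~\max_{M\le N}D_d(\vx;M)>\tfrac12N^{1/2}\cL^{3/2+\eps}\Bigr\}\Bigr)\ll\cL^{-1-\eps}.
$$
The right-hand side is summable over $N=2^i$. The Borel--Cantelli lemma, followed by rounding $N$ up to a power of two, completes the proof.

\begin{thebibliography}{99}

\bibitem{ABT} C. Aistleitner, I. Berkes and R. Tichy,
`Lacunary sequences in analysis, probability and number theory',
{\it Preprint\/}, 2023, available at \url{https://arxiv.org/abs/2301.05561}.

\bibitem{Bak} R. C. Baker,
`Metric number theory and the large sieve',
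{\it J. London Math. Soc.\/}, {\bf 24} (1981), 34--40.

\bibitem{BePh} I. Berkes and W. Philipp,
`The size of trigonometric and Walsh series and uniform distribution mod 1',
{\it J. London Math. Soc.\/}, {\bf 50} (1994), 454--464.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart,
{\it Concentration inequalities: A nonasymptotic theory of independence\/},
Oxford Univ. Press, 2013.

\bibitem{Cas} J. W. S. Cassels,
`Some metrical theorems of Diophantine approximation, III',
{\it Proc. Cambridge Philos. Soc.\/}, {\bf 46} (1950), 219--225.

\bibitem{ChSh} C. Chen and I. E. Shparlinski,
`Hausdorff dimension of the large values of Weyl sums',
{\it J. Number Theory\/}, {\bf 214} (2020), 27--37.

\bibitem{DiSt} I. Dinur and D. Steurer,
`Direct product testing',
{\it Proc. 29th IEEE Conf. on Computational Complexity\/}, 2014, 188--196.

\bibitem{ErKo} P. Erd\H{o}s and J. F. Koksma,
`On the uniform distribution modulo 1 of sequences $(f(n,\theta))$',
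{\it Indag. Math.\/}, {\bf 11} (1949), 299--302.

\bibitem{Kar} G. A. Karagulyan,
`On Weyl multipliers of the rearranged trigonometric system',
{\it Sb. Math.\/}, {\bf 211} (2020), 1704--1736.

\bibitem{KaSa} B. S. Kashin and A. A. Saakyan,
{\it Orthogonal series\/}, Amer. Math. Soc., Providence, RI, 1989.

\bibitem{LeRa} M. Lewko and M. Radziwi\l\l,
`Refinements of G\'al's theorem and applications',
{\it Adv. Math.\/}, {\bf 305} (2017), 280--297.

\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao,
`Fourier uniformity of bounded multiplicative functions in short intervals on average',
{\it Invent. Math.\/}, {\bf 220} (2020), 1--58.

\bibitem{MoVa} H. L. Montgomery and R. C. Vaughan,
`Exponential sums with multiplicative coefficients',
{\it Invent. Math.\/}, {\bf 43} (1977), 69--82.

\bibitem{Pil} C. Pilatte,
`Improved bounds for the Fourier uniformity conjecture',
{\it Preprint\/}, 2026, available at \url{https://arxiv.org/abs/2604.26564}.

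\bibitem{Ul} P. L. Ul'yanov,
`Solved and unsolved problems in the theory of trigonometric and orthogonal series',
{\it Russian Math. Surveys\/}, {\bf 19} (1964), no.~1, 1--62.

\bibitem{Wal} M. N. Walsh,
`Local uniformity through larger scales',
{\it Geom. Funct. Anal.\/}, {\bf 31} (2021), 981--991.

\bibitem{Weyl} H. Weyl,
`\"Uber die Gleichverteilung von Zahlen mod. Eins',
{\it Math. Ann.\/}, {\bf 77} (1916), 313--352.

\end{thebibliography}

\end{document}
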